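\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{times}

\title{An injective test for treeable equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Ana}{{\it\Sigma}^{1}_{1}}
\newcommand{\Ca}{{\it\Pi}^{1}_{1}}
\newcommand{\Bor}{{\it\Delta}^{1}_{1}}
\newcommand{\boratwo}{{\bf\Sigma}^{0}_{2}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\E}{\mathbb{E}_1}
\newcommand{\W}{\mathbb{W}}
\newcommand{\U}{{\cal U}}
\newcommand{\game}{{\cal G}}
\newcommand{\head}[1]{\bigskip\noindent\underline{\bf #1}\nopagebreak\medskip\nopagebreak}
\newcommand{\pf}{\noindent{\bf Proof.}~}
\newcommand{\eop}{\hfill$\square$\bigskip}
\newcommand{\pt}{\medskip\noindent$\bullet$ }

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

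\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{{\it 2020 Mathematics Subject Classification.} Primary: 03E15, Secondary: 05D10, 54H05}
\footnotetext{{\it Keywords and phrases.} acyclic, Borel, dichotomy, essentially countable, idempotent ultrafilter, injective, reduction, treeable}}

\noindent{\bf Abstract.} We prove that a treeable Borel equivalence relation is essentially countable or contains a closed copy of $\E$. This answers a question of Hjorth, and removes the topological assumption from a theorem of Clemens, Lecomte and Miller. The result comes from a dichotomy for arbitrary analytic acyclic graphs, with an injective reduction on the whole product. The main tool is a Mycielski-type theorem for $\E$ which applies to Borel relations of any complexity.

\section{Introduction}

Unexplained notation is that of [K]. This paper is about dichotomies for acyclic analytic relations. Such a dichotomy says that a relation which is not simple contains a fixed complicated example, called a test. Its strength depends on the meaning of ``contains'', and one would like to have the second of the following notions.

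\begin{defi} Let $A$, $B$ be relations on Polish spaces $X$, $Y$. We write $A\leq_BB$ if there is a Borel map $f\!:\!X\to Y$ with $A=(f\times f)^{-1}(B)$. We write $A\sqsubseteq_cB$ if $f$ can be chosen injective and continuous.\end{defi}

A Borel subset of a product of two Polish spaces is {\bf potentially} in a class $\bf\Gamma$, or $\mbox{pot}({\bf\Gamma})$, if it is in $\bf\Gamma$ for some finer Polish topologies on the factors. Lecomte found a test for this property for each Wadge class of Borel sets (see [L1]). His maps need not be injective, and they are reductions on a closed subset of the product only. Both defects come from cycles. Lecomte and Zamora showed in [L-Z] that acyclicity restores injectivity for the first classes of the hierarchy. In [L2], reductions on the whole product are obtained for the acyclic relations satisfying an extra topological assumption, such as having an acyclic closure.

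The same obstacle appears in the basic problem about the equivalence relations generated by acyclic graphs. This is the problem that we solve here.

\begin{defi} (a) A {\bf forest} on a set $X$ is an irreflexive symmetric relation $G$ on $X$ with no cycle. Its path distance is $d_G\!:\!X^2\to\omega\cup\{\infty\}$, and $E_G:=\{d_G<\infty\}$. The classes of $E_G$ are the {\bf components} of $G$.\smallskip

(b) A Borel equivalence relation $E$ is {\bf treeable} if $E=E_G$ for some Borel forest $G$.\smallskip

(c) It is {\bf countable} if its classes are countable, and {\bf essentially countable} if $E\leq_BF$ for some countable Borel equivalence relation $F$.\end{defi}

\noindent{\bf Notation.} We set $\X:=(2^\omega)^\omega$ and, for $x,y\in\X$,
$$\ell(x,y):=\min\{n\in\omega\mid\forall i\geq n\ \ x_i=y_i\},$$
with $\min\emptyset:=\infty$. The equivalence relation $\E$ is $\{\ell<\infty\}$. A {\bf scale} is a strictly increasing map $h\!:\!\omega\to\omega$ with $h(0)=0$, extended by $h(\infty):=\infty$. If $R$ is a relation, then $s(R):=R\cup R^{-1}$.\bigskip

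The relation $\E$ is treeable: join each nonzero point to the point obtained by replacing its first nonzero coordinate with $0^\infty$. The following results can be found in [K-Lo].

\begin{thm}\label{KL} (Kechris, Louveau) (a) $\E$ is not essentially countable. In fact, it is not Borel reducible to the orbit equivalence relation of a Borel action of a Polish group.\smallskip

(b) If $E$ is a Borel equivalence relation and $E\leq_B\E$, then $E$ is essentially countable or $\E\leq_BE$.\end{thm}

Hjorth asked whether the alternative in (b) holds for every treeable Borel equivalence relation (see [H] and [C-L-M]). Clemens, Lecomte and Miller proved in [C-L-M] that if $E_G$ is not essentially countable, then there is a homomorphism from $\E$ into $E_G$ with a control on the distances in $G$. They could turn it into a reduction under a topological assumption. Roughly speaking, $G$ has to be contained in a forest for which all the relations $\{d\leq k\}$ are $F_\sigma$. We show that no assumption is needed.

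\pt Our first result answers Hjorth's question.

\begin{thm}\label{equiv} Let $E$ be a Borel equivalence relation on a Polish space. Assume that $E$ is treeable, or just Borel reducible to a treeable Borel equivalence relation. Then exactly one of the following holds:\smallskip

(a) $E$ is essentially countable,\smallskip

(b) $\E\sqsubseteq_cE$.\end{thm}

\noindent$\bullet$ It comes from a dichotomy for analytic forests, in which the test determines all the distances.

\begin{thm}\label{forest} Let $X$ be a Polish space, $G$ be an analytic forest on $X$, and $W$ be a Borel subset of $X$. Then exactly one of the following holds:\smallskip

(a) there are a Borel forest $G'\supseteq G$ on $X$ and a Borel set $B\subseteq X$ such that $B$ has a countable intersection with each component of $G'$, and meets each component of $G'$ which meets $W$,\smallskip

(b) there are $f\!:\!\X\to W$ continuous and a scale $h$ such that $d_G\big(f(x),f(y)\big)=2h\big(\ell(x,y)\big)$ for all $x,y\in\X$.\smallskip

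\noindent If $G$ is Borel, then we can take $G'=G$ in (a).\end{thm}

Note that the map in (b) is injective, and reduces $\E$ to $E_G$. We deduce that $\E$ is present behind every acyclic test for a class containing $\boratwo$ (see Corollary \ref{pot}).

\pt The difficulty is to keep the images of inequivalent points in different components. The usual constructions avoid one closed set at each step, which explains the $F_\sigma$ assumption. The next result is the heart of the paper. It involves neither equivalence relations other than $\E$, nor any bound on the complexity.

\begin{thm}\label{myc} Let $(R_l)_{l\in\omega}$ be a sequence of Borel relations on $\X$. Then one of the following holds:\smallskip

(a) there is $l$ such that, for each $N\geq1$, we can find $z_0,\ldots,z_6\in\X$ with $(z_e,z_{e+1})\in s(R_l)$ for each $e<6$, $z_0,\ldots,z_5$ pairwise $\E$-inequivalent, and $\ell(z_0,z_6)=N$,\smallskip

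(b) there are $\varphi\!:\!\X\to\X$ continuous and a scale $m$ such that $\ell\big(\varphi(x),\varphi(y)\big)=m\big(\ell(x,y)\big)$ for all $x,y\in\X$, and $\big(\varphi(x),\varphi(y)\big)\notin\bigcup_{l\in\omega}R_l$ whenever $(x,y)\notin\E$.\end{thm}

For example, a Borel graph on $\X/\E$ with no cycle of length six has an independent set which is a copy of $\X/\E$.\bigskip

In Section 3 we build a homomorphism from $\E$. For Borel forests, this half of the argument is in essence due to Clemens, Lecomte and Miller. We give a short proof of the version that we need. Sections 4 and 5 contain the proof of Theorem \ref{myc}, and are independent of Section 3. They use three classical ideas: the Galvin--Glazer method of idempotent ultrafilters, applied to words as in [F-Ka], the Ramsey property of convexly ordered ultrametric spaces (see [N]), and games in which one player chooses large sets, as in [Kas]. What is new is a game in which a winning strategy for one player gives a copy of $\E$, while six runs of a winning strategy for the other one can be closed into a hexagon. The pieces are put together in Section 6.

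\section{Generalities}

\head{Forests}

A {\bf walk} in a forest $G$ is a finite or infinite sequence $(c_i)$ of points, consecutive terms being $G$-related. It is {\bf reduced} if $c_i\neq c_{i+2}$ whenever this makes sense. A reduced walk is injective, and if it has $n$ steps, then its ends are at distance $n$. In particular, if $G'\supseteq G$ is a forest, then $d_{G'}=d_G$ on $E_G$. A {\bf ray} is an infinite reduced walk.

A finite reduced walk is determined by its ends. As injective Borel images of Borel sets are Borel, $d_G$ and $E_G$ are Borel if $G$ is. Similarly, $E_G$ is $\Bor$ if $G$ is.

\head{The relation $\E$}

Fix a bijection $k\mapsto\big((k)_0,(k)_1\big)$ from $\omega$ onto $\omega^2$ with $(k)_0\leq k$, and set $\lambda(k):=(k)_0+1$. We identify $\alpha\in2^\omega$ with the point $x\in\X$ defined by $x_{(k)_0}\big((k)_1\big):=\alpha(k)$. Then
$$\ell(\alpha,\beta)=\sup\{\lambda(k)\mid\alpha(k)\neq\beta(k)\},$$
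with $\sup\emptyset:=0$. The same formula defines $\ell(s,t)$ for $s,t\in2^k$. Note that $\ell(s,t)\leq k$ in this case.

\head{Effective theory}

We will use the following facts, for points and subsets of $\omega^\omega$ and of its powers, and their relativizations. See 4D and 4F.1 in [M] for the first three, and [Ha-Ma-S] for the last one.\medskip

(E1) The relation ``$a\in\Bor(c)$'' is $\Ca$ and transitive.\smallskip

(E2) A $\Ana(c)$ set containing a point which is not in $\Bor(c)$ is uncountable.\smallskip

(E3) If $W$ is $\Bor$, $Q$ is $\Ca$, and for each $x\in W$ there is $z\in\Bor(x)$ with $(x,z)\in Q$, then $Q$ contains the graph of a Borel map defined on $W$.\smallskip

(E4) (First reflection theorem) If a property of sets is $\Ca$ on $\Ana$, then each $\Ana$ set having this property is contained in a $\Bor$ set having it.

\section{Steep rays}

In this section, $G$ is a $\Ana$ forest on $\omega^\omega$ and $W$ is a ${\it\Pi}^0_1$ subset of $\omega^\omega$.

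\begin{defi} A pair $(a,c)$ is {\bf steep} if $a\notin\Bor(c)$. A ray $(c_i)_{i\in\omega}$ is {\bf steep} if $(c_{i-1},c_i)$ is steep for infinitely many $i$'s.\end{defi}

Both notions are $\Ana$, by (E1).

\begin{lem}\label{noray} Assume that $G$ is $\Bor$ and that no steep ray starts in $W$. Then there is a Borel set $B$ which has a countable intersection with each component of $G$, and meets each component which meets $W$.\end{lem}

\pf We set $P:=\{x\in\omega^\omega\mid\forall z\ \big((x,z)\in E_G\Rightarrow x\in\Bor(z)\big)\}$. This set is $\Ca$, and has a countable intersection with each component.

\pt Let $K$ be a component disjoint from $P$. We show that each point of $K$ is the origin of a steep ray. Say that a finite reduced walk is good if its last step is steep. Each $y\in K$ is the origin of a good walk. Indeed, there is $z\in K$ with $y\notin\Bor(z)$, and some step of the reduced walk from $y$ to $z$ is steep, by transitivity.

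It is thus enough to see that each good walk in $K$ has a good proper extension. Let $(a,c)$ be its last step. The set of points $b$ such that some good walk begins with $(c,b)$ is $\Ana(c)$ and not empty. If it contains $a$, then it is uncountable, by (E2). So it contains some $b\neq a$ in any case, and the concatenation of the two walks is reduced.

\pt Therefore each $x\in W$ is $E_G$-related to some $z\in P$, and $z\in\Bor(x)$ by definition of $P$. By (E3), there is a Borel map $\theta\!:\!W\to P$ with $\big(x,\theta(x)\big)\in E_G$. The separation theorem gives a Borel set $B$ with $\theta[W]\subseteq B\subseteq P$.\eop

\begin{prop}\label{ray} Assume that some steep ray starts in $W$. Then there are $g\!:\!\X\to W$ continuous and a scale $h$ such that $d_G\big(g(\alpha),g(\beta)\big)=2h\big(\ell(\alpha,\beta)\big)$ whenever $(\alpha,\beta)\in\E$.\end{prop}

\pf Let $F\subseteq(\omega^\omega)^3$ be a ${\it\Pi}^0_1$ set with projection $G$. A code for a walk $(c_i)$ is a sequence $(\zeta_i)$ with $(c_i,c_{i+1},\zeta_i)\in F$.

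\pt We construct, by induction on $k$, natural numbers $h(k+1)>h(k)$ and $N_k>h(k+1)+1$, with $(N_k)$ strictly increasing, and for each $s\in2^k$ a steep ray $c^s$ starting in $W$, with a code $\zeta^s$. We want the following conditions to hold for $s\neq t\in2^k$ and $\epsilon\in2$:
$$\begin{array}{l}
(1)\ (c^s_{h(n)-1},c^s_{h(n)})\mbox{ is steep if }1\leq n\leq k+1\cr
(2)\ \mbox{if }n=\ell(s,t)\mbox{, then }c^s_i=c^t_i\mbox{ for }i\geq h(n)\mbox{, and }c^s_{h(n)-1}|N_k\neq c^t_{h(n)-1}|N_k\cr
(3)\ c^s_i|N_k\neq c^s_{i+2}|N_k\mbox{ if }i\leq k\cr
(4)\ c^{s\epsilon}_i|N_k=c^s_i|N_k\mbox{ and }\zeta^{s\epsilon}_i|N_k=\zeta^s_i|N_k\mbox{ if }i<N_k
\end{array}$$
(conditions (1), (3) and (4) are required for every $s$, including $s=\emptyset$).

\pt Assume that this has been done. By (4), $g_i(\alpha):=\lim_kc^{\alpha|k}_i$ exists and depends continuously on $\alpha$, and the codes converge too. As $F$ and $W$ are closed, $\big(g_i(\alpha)\big)_{i\in\omega}$ is a walk starting in $W$. It is reduced, by (3). If $1\leq n=\ell(\alpha,\beta)<\infty$, then $\ell(\alpha|k,\beta|k)=n$ for large $k$. By (2), $g_{h(n)}(\alpha)=g_{h(n)}(\beta)$ and $g_{h(n)-1}(\alpha)\neq g_{h(n)-1}(\beta)$. So the walk
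$$g_0(\alpha),\ldots,g_{h(n)}(\alpha),g_{h(n)-1}(\beta),\ldots,g_0(\beta)$$
is reduced, and $g:=g_0$ is as desired.

\pt Let us carry out the construction. The assumption gives $c^\emptyset$, and we choose $\zeta^\emptyset$, $h(1)$ and $N_0$ accordingly. Assume that level $k$ is built, and set $n:=\lambda(k)\leq k+1$. Let $K$ be a class of the equivalence relation ``$\ell(s,t)<n$'' on $2^k$. By (2), the points $a:=c^s_{h(n)-1}$ and $c:=c^s_{h(n)}$ do not depend on $s\in K$. A {\bf copy} for $K$ is a family $(b^s)_{s\in K}$ of coded reduced walks with $h(n)$ steps, going from $W$ to $c$, such that\smallskip

- $(b^s_{h(j)-1},b^s_{h(j)})$ is steep if $1\leq j\leq n$,\smallskip

- $b^s_i=b^t_i$ if $h\big(\ell(s,t)\big)\leq i\leq h(n)$,\smallskip

- for $i<h(n)$, the $i$th terms of $b^s$ and of its code have the same first $N_k$ digits as $c^s_i$ and $\zeta^s_i$.\smallskip

\noindent The point $b^s_{h(n)-1}$ does not depend on $s\in K$, and we call it the tip of the copy. The set of tips is $\Ana(c)$. It contains $a$, since the initial parts of the $c^s$'s form a copy. By (1) and (E2), it is uncountable. So we can choose a copy for each class, in such a way that the tips are pairwise distinct and lie on none of the rays $c^t$, $t\in2^k$.

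We set $c^{s0}:=c^s$, and let $c^{s1}$ be $b^s$ followed by $(c^s_i)_{i>h(n)}$, with the corresponding codes. The choice of the tips ensures that $c^{s1}$ is reduced, so it is a steep ray. Condition (4) holds, as well as (1) for the indices up to $k+1$.

We check the equalities and the inequality in (2) for distinct $s\epsilon,t\epsilon'$. If $\ell(s,t)>n$, then they involve only points which have not been changed. If $\ell(s\epsilon,t\epsilon')=n$, then the two rays agree from $h(n)$ on, and differ at $h(n)-1$ by induction or by the choice of the tips. In the remaining case, $\epsilon=\epsilon'$ and $\ell(s,t)<n$, and we use the induction assumption and the definition of a copy.

All the new rays agree from $h(k+1)$ on. We choose $h(k+2)>h(k+1)$ at the end of a steep step of this common part, and then $N_{k+1}$ large enough.\eop

\section{Idempotent ultrafilters}

\head{Words}

A {\bf letter} is an element of $2^\omega$. A {\bf word} is a finite sequence of letters, whose places are numbered from $1$. We identify an infinite sequence $(a_j)_{j\geq1}$ of letters with the point $x\in\X$ defined by $x_n(j-1):=a_j(n)$. If $u,v$ are words of the same length, then $\ell(u,v)$ is the least $n\leq\infty$ such that $u_j(i)=v_j(i)$ for each place $j$ and each $i\geq n$. If two points of $\X$ are cut into words at the same places, then the value of $\ell$ on these points is the supremum of its values on the pairs of pieces.

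For $n\geq1$, let $\W_n$ be the set of pairs $(u,v)$ of words of the same length with $\ell(u,v)=n$. It is a semigroup under coordinatewise concatenation. If $w\in\W_n$ and $A\subseteq\W_n$, then we set $w^{-1}A:=\{w'\in\W_n\mid ww'\in A\}$. The compact space $\beta\W_n$ of ultrafilters on $\W_n$ is a semigroup under
$$A\in\U{\cal V}\ \Leftrightarrow\ \{w\in\W_n\mid w^{-1}A\in{\cal V}\}\in\U,$$
and the product is continuous in $\U$. We will use two standard facts (see 2.5 and 4.14 in [Hi-St]).\medskip

(U1) A nonempty compact Hausdorff semigroup whose product is continuous in the first variable contains an idempotent.\smallskip

(U2) If $\U$ is idempotent, then each set in $\U$ contains a set $A\in\U$ such that $w^{-1}A\in\U$ for each $w\in A$.

\head{Configurations}

\begin{defi} A {\bf configuration} is a finite linearly ordered set $C$, with a symmetric map $\delta\!:\!C^2\to\omega$ vanishing exactly on the diagonal, such that $\delta(p,r)=\max\big(\delta(p,q),\delta(q,r)\big)$ if $p<q<r$. We set $\varepsilon(p,q):=1$ if $p<q$, and $\varepsilon(p,q):=-1$ if $q<p$.\end{defi}

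So $\delta$ is an ultrametric whose balls are intervals. We say that sets $A_n\subseteq\W_n$ {\bf realize} $C$ if there are words $(w_p)_{p\in C}$ with $(w_p,w_q)\in A_{\delta(p,q)}$ whenever $p<q$.

\begin{lem}\label{idem} There are idempotents $\U_n\in\beta\W_n$, $n\geq1$, such that any sets $A_n\in\U_n$ realize every configuration.\end{lem}

\pf Say that $(\U_n)\in\prod_{n\geq1}\beta\W_n$ is coherent if any sets $A_n\in\U_n$ realize every configuration. By (U1), it is enough to see that the coherent sequences form a nonempty closed subsemigroup.\medskip

\noindent{\bf Claim.} {\it Let $N\geq1$, and fix a finite partition of $\W_n$ for each $1\leq n\leq N$. Then there are cells $A_1,\ldots,A_N$ of these partitions which realize every configuration of diameter at most $N$.}\medskip

If $\vec\imath=(i_0,\ldots,i_{N-1})$ is a sequence of positive integers less than $L$, then let $w(\vec\imath,L)$ be the word of length $L$ whose $j$th letter is the characteristic function of $\{k<N\mid i_k=j\}$. Let $1\leq n\leq N$. To positive integers
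$$i_{N-1}<\cdots<i_0<i'_{n-1}<\cdots<i'_0<L\eqno(*)$$
we associate the pair $\big(w(\vec\imath,L),w(\vec\imath\,',L)\big)\in\W_n$, where $i'_k:=i_k$ if $k\geq n$. Ramsey's theorem gives an infinite set $H$ and cells $A_1,\ldots,A_N$ such that, for each $n$, this pair is in $A_n$ as soon as the integers in $(*)$ are in $H$.

Let $C$ be a configuration of diameter at most $N$, and $B_k(p):=\{q\in C\mid\delta(p,q)\leq k\}$. We order the pairs $\big(k,B_k(p)\big)$, where $k<N$ and $p\in C$, according to the least element of the ball, and by decreasing $k$ in case of a tie. We label them increasingly with elements of $H$, and choose $L\in H$ above the labels. Let $i_k(p)$ be the label of $\big(k,B_k(p)\big)$, and $w_p:=w(\vec\imath(p),L)$. Assume that $p<q$ and $\delta(p,q)=n$. Then $i_k(p)=i_k(q)$ if $k\geq n$. If $k<n$, then $B_k(q)$ is an interval containing $q$ and not $p$, so that it lies above $p$. Thus $\vec\imath(p)$ and $\vec\imath(q)$ are arranged as in $(*)$, and $(w_p,w_q)\in A_n$.\hfill$\diamond$

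\pt Given $N$ and the partitions, the sequences $(\U_n)$ which select cells as in the claim form a nonempty closed set. This set decreases when $N$ increases and the partitions are refined. The intersection of all these sets is the set of coherent sequences, which is therefore closed and not empty.

\pt Let $(\U_n)$, $({\cal V}_n)$ be coherent, $A_n\in\U_n{\cal V}_n$, and $C$ be a configuration. There are words $w_p$ such that $(w_p,w_q)^{-1}A_{\delta(p,q)}\in{\cal V}_{\delta(p,q)}$ if $p<q$. Taking finite intersections, we get words $w'_p$ such that $(w'_p,w'_q)\in(w_p,w_q)^{-1}A_{\delta(p,q)}$ if $p<q$. The words $w_pw'_p$ show that the $A_n$'s realize $C$.\eop

\noindent{\bf Notation.} We fix such a sequence. We set $\U_{n,1}:=\U_n$, and let $\U_{n,-1}$ be the image of $\U_n$ by $(u,v)\mapsto(v,u)$, which is also idempotent. Lemma \ref{idem} will be used in the following form.\medskip

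\noindent$(\dagger)$ {\it Let $C$ be a configuration, and assume that finitely many sets in $\U_{\delta(p,q),\varepsilon(p,q)}$ are given for each $p\neq q$. Then there are words $(w_p)_{p\in C}$ of the same length such that each $(w_p,w_q)$ is in $\W_{\delta(p,q)}$ and in all the sets given for $(p,q)$.}

\begin{lem}\label{polygon} Let $r\geq3$, and $n_e\geq1$, $\varepsilon_e\in\{-1,1\}$ for $e\in\mathbb{Z}/r\mathbb{Z}$. Assume that $\varepsilon_e$ is not constant on the set of $e$'s for which $n_e$ is maximal. Then there is a configuration on $\mathbb{Z}/r\mathbb{Z}$ with $\delta(e,e+1)=n_e$ and $\varepsilon(e,e+1)=\varepsilon_e$, whose nonzero distances are among the $n_e$'s.\end{lem}

\pf We view the data as a polygon whose edges have a label and an orientation. We prove the result together with its analogue for paths, which needs no assumption on the orientations, by induction on the number of edges. Erase the edges with the maximal label $n$. This leaves some paths, possibly reduced to a point, and each of them carries a suitable configuration. If we contract these paths, then the erased edges form an oriented path, or an oriented polygon in which both directions occur. There is no directed cycle in either case. So we can order the contracted paths linearly, in accordance with the erased edges. We put their configurations side by side in this order, at mutual distance $n$.\eop

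\section{Avoiding Borel relations}

\head{The game}

A pair of inequivalent points will be built from words whose level increases. At level $n$, we have to choose between $\U_{n,1}$ and $\U_{n,-1}$. If these choices were left free, then they could all point the same way around a cycle, and Lemma \ref{polygon} would not apply. So we attach a sign to each {\it place}, and use at {\it level} $n$ the sign of {\it place} $n$.

\begin{defi} A {\bf position} is a tuple $P=(u,v,\sigma,n)$, where $u,v$ are words of the same length $L$, $\sigma\in\{-1,1\}^{\{1,\ldots,L\}}$, and $1\leq n<L$. If $R$ is a relation on $\X$, then the game $\game(R,P)$ starts at $P$ and has infinitely many rounds. A round starting at $(u,v,\sigma,n)$ is played as follows, $\gamma$ being the last term of $\sigma$.\smallskip

- Player I announces a {\bf level} $n'$ and a {\bf sign} $\gamma'$. The pair $(n',\gamma')$ has to be $(n,\gamma)$, $(n,-\gamma)$ or $(n+1,\gamma)$. These announcements are called {\bf stay}, {\bf flip} and {\bf rise}, respectively.\smallskip

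- Player II chooses $A\in\U_{n',\sigma(n')}$.\smallskip

- Player I chooses $(u',v')\in A$.\smallskip

\noindent The new position is $(uu',vv',\sigma',n')$, where $\sigma'$ extends $\sigma$ and has the value $\gamma'$ on the new places. The words converge to a pair $(x,y)\in\X^2$. Player I wins if there are infinitely many rises, there is a flip between any two rises, and $(x,y)\in R$.\end{defi}

If $R$ is Borel, then this game is determined, by Martin's theorem for Borel games on an arbitrary set (see 20.5 in [K]).

\head{The construction of a hexagon}

\begin{prop}\label{one} Assume that Player I has a winning strategy $\tau$ in $\game(R,P)$, and let $N\geq1$. Then there are $z_0,\ldots,z_6\in\X$ with $(z_e,z_{e+1})\in s(R)$ for each $e<6$, $z_0,\ldots,z_5$ pairwise $\E$-inequivalent, and $\ell(z_0,z_6)=N$.\end{prop}

\pf We build six runs, numbered by $e<6$, in which Player I follows $\tau$. At each moment, $z_0,\ldots,z_6$ are words of the same length, and they will converge to the required points. Run $e$ produces $(z_e,z_{e+1})$ if $e$ is even, and $(z_{e+1},z_e)$ if $e$ is odd. At the beginning, $z_i$ is the first word of $P$ if $i$ is even, and the second one if $i$ is odd.

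\pt {\it Open rounds.} Assume that Player I has just made an announcement, and let $\U$ be the ultrafilter in which Player II has to play. The set of pairs given by $\tau$ in answer to some move of Player II is in $\U$, since otherwise Player II could play its complement. For each pair $w$ in this set, we fix a move of Player II to which $\tau$ answers $w$. This determines the next announcement, among three possible ones. Using (U2), we get a set $A\in\U$ of such pairs on which the next announcement is constant, and such that $w^{-1}A\in\U$ for each $w\in A$. We call this constant the {\bf forecast}.

At each moment, run $e$ is in such an open round, with an announced level $n_e$, an announced sign $\gamma_e$, a set $A_e$ and a forecast. The pair of words of run $e$ consists of the pair in its last position followed by a {\bf pending} pair $w_e$, which is empty or in $A_e$. Let $\sigma_e$ be the sequence of signs of the last position, extended by $\gamma_e$ on the places of $w_e$. We set $\overline\gamma_e:=(-1)^e\gamma_e$ and $\overline\sigma_e:=(-1)^e\sigma_e$. The state is {\bf admissible} if\smallskip

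(i) the $\overline\gamma_e$'s are not all equal,\smallskip

(ii) for $n:=\max_en_e$, the signs $\overline\sigma_e(n)$ with $n_e=n$ are not all equal.

\pt {\it Extensions.} In an admissible state, Lemma \ref{polygon} gives a configuration on $\mathbb{Z}/6\mathbb{Z}$ with $\delta(e,e+1)=n_e$ and $\varepsilon(e,e+1)=\overline\sigma_e(n_e)$. By $(\dagger)$, we can append words of the same length to $z_0,\ldots,z_5$, and append to $z_6$ the same word as to $z_0$, in such a way that the pair appended in run $e$ is in $w_e^{-1}A_e$ (in $A_e$ if $w_e$ is empty). Indeed, this set is in $\U_{n_e,\sigma_e(n_e)}$, and the factor $(-1)^e$ accounts for the order of the two words of run $e$. The new pending pairs are in the $A_e$'s. We call this operation an {\bf extension}.

There is one exception. In the first extension for which $\max_en_e\geq N$, we use a configuration on $\mathbb{Z}/7\mathbb{Z}$ instead, the extra edge from $6$ to $0$ having the label $N$ and any orientation. Lemma \ref{polygon} still applies, and the pair of words appended to $z_0$ and $z_6$ is in $\W_N$.

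We will make extensions in admissible states only. As the six runs start at the same position, (i) implies that the following always holds:\smallskip

(iii) for each place $j$ of the current words, the six signs $\overline\sigma_e(j)$ are not all equal.

\pt {\it Advances.} To {\bf advance} some of the runs is to do the following. In each of them, we complete the open round so that Player I plays the pending pair. Player I then announces the forecast, and a new round is open, with an empty pending pair. Then we make one extension. This is allowed if the new state is admissible.

As $\tau$ is winning, a run which is advanced repeatedly must reach a round whose forecast is a rise. Moreover, after a rise, it must flip before it rises again.

\pt {\it The schedule.} The first announcement is the same in the six runs, so the first state is admissible. We make one extension. We then proceed by phases. At the beginning of a phase, all the runs have the same level $n$, and the words have length at least $n+1$. We are also given two disjoint pairs of runs: two {\bf leaders}, whose signs $\overline\sigma_e(n+1)$ are opposite, and two {\bf anchors}, whose signs $\overline\gamma_e$ are opposite. In the first phase the $\sigma_e$'s are equal, and we take the leaders $0,1$ and the anchors $2,3$. A phase has four parts.\smallskip

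1. We advance each leader until its forecast is a rise. Then we advance the two leaders together, so that both of them reach level $n+1$.\smallskip

2. We advance each of the two runs which are neither leaders nor anchors until it reaches level $n+1$.\smallskip

3. The words now have length at least $n+2$. By (iii), we can choose two new leaders, whose signs $\overline\sigma_e(n+2)$ are opposite. As there are six runs, we can choose two new anchors which are neither new leaders nor old anchors. Both of them have just risen. If their signs $\overline\gamma_e$ are equal, then we advance one of them until it has flipped. Its level is still $n+1$.\smallskip

4. We advance each old anchor until it reaches level $n+1$.\smallskip

\noindent Each part is finite, and we are then ready for the next phase. Condition (i) is ensured by the old anchors in parts 1--3, and by the new anchors in part 4. Condition (ii) follows from (iii) as long as all the levels are equal to $n$, and is ensured by the old leaders afterwards. So all the advances are allowed.

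\pt Each run is advanced in each phase, so we get six infinite runs according to $\tau$. Thus the limit points satisfy $(z_e,z_{e+1})\in s(R)$. The exceptional extension occurs exactly once, so that $\ell(z_0,z_6)=N$. Finally, in any other extension of the phase starting at level $n$, the words appended to $z_0,\ldots,z_5$ are pairwise at $\ell$-distance at least $n$. So these six points are pairwise inequivalent.\eop

\head{The construction of a copy of $\E$}

\begin{prop}\label{two} Let $(R_l)_{l\in\omega}$ be relations on $\X$. Assume that Player II has a winning strategy in $\game(R_l,P)$ for each $l$ and each position $P$. Then condition (b) in Theorem \ref{myc} holds.\end{prop}

\pf We fix a winning strategy for each $l$ and each $P$. We construct the scale $m$, words $u_s$ of length $m(|s|+1)$ for $s\in2^{<\omega}$, with $u_s\subseteq u_{s\epsilon}$, and signs $\pi(j)\in\{-1,1\}$ for $j\geq1$. The continuous map $\varphi$ is defined by $\varphi(\alpha):=\bigcup_ku_{\alpha|k}$. We start with $m(1):=1$, any word $u_\emptyset$ of length one, and $\pi(1):=1$.

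\pt {\it The stages.} At the beginning of stage $k$, we know $m(k+1)$, $(u_s)_{s\in2^k}$, and $\pi(j)$ for $j\leq m(k+1)$. For $1\leq r\leq m\big(\lambda(k)\big)$, we define a configuration $C_{k,r}$ on $2^{k+1}$. We give the weight $m\big(\lambda(i)\big)$ to each coordinate $i<k$, and the weight $r$ to the coordinate $k$. If $p\neq q$, then $\delta(p,q)$ is the largest weight $n$ of a coordinate at which $p$ and $q$ differ, and
$$\varepsilon(p,q):=\pi(n)\big(q(i)-p(i)\big),$$
where $i$ is the least coordinate of weight $n$ at which they differ. This is a lexicographic order in which the coordinates are read by decreasing weight, so we do get a configuration.

For $p\in2^{k+1}$, the word $u_p$ is obtained from $u_{p|k}$ in several steps. There are two steps for each $r=1,\ldots,m\big(\lambda(k)\big)$, taken in this order. In each of them we append words $w_p$ given by $(\dagger)$ applied to $C_{k,r}$, with sets specified below. On the new places, we set $\pi:=(-1)^r$ in the first step, and $\pi:=(-1)^{r+1}$ in the second one. We let $m(k+2)$ be the length reached at the end of the stage.

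Whatever the sets are, $\ell(w_p,w_q)=\delta(p,q)$ in each step. This distance is at most $m\big(\ell(p,q)\big)$, with equality in the last step of the stage. Thus $\ell\big(\varphi(\alpha),\varphi(\beta)\big)=m\big(\ell(\alpha,\beta)\big)$ for all $\alpha,\beta$.

\pt {\it The runs.} Let $(\alpha,\beta)\notin\E$. For $n\geq1$, let $i_n$ be the least $i$ with $\alpha(i)\neq\beta(i)$ and $\lambda(i)\geq n$. We set $\eta_n:=\beta(i_n)-\alpha(i_n)$, and
$$\sigma(j):=\eta_n\pi(j)\ \mbox{ if }\ m(n-1)<j\leq m(n).$$
Let $l\in\omega$, and let $k_0\geq l$ be least with $\alpha|k_0\neq\beta|k_0$. Then
$$P:=\Big(u_{\alpha|k_0},\ u_{\beta|k_0},\ \sigma|\{1,\ldots,m(k_0+1)\},\ m\big(\ell(\alpha|k_0,\beta|k_0)\big)\Big)$$
is a position, since $\ell(\alpha|k_0,\beta|k_0)\leq k_0$. We view each step of each stage $k\geq k_0$ as a round of $\game(R_l,P)$. Set $p:=\alpha|(k+1)$ and $q:=\beta|(k+1)$. Player I announces the level $\delta(p,q)$ computed in $C_{k,r}$, and the value of $\sigma$ on the places created by this step, which is $\eta_{k+2}(-1)^r$ or $\eta_{k+2}(-1)^{r+1}$. Player II follows the fixed strategy, and Player I answers $(w_p,w_q)$.

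The announcements are legal. In the first step of a stage, the level does not change, since $r=1$. So this is a stay or a flip. In the first step for some $r\geq2$, the sign does not change, and the level increases by at most one. So this is a stay or a rise. The second step for each $r$ is a flip. In particular, there is a flip between any two rises. There are infinitely many rises, since $\ell(\alpha,\beta)=\infty$.

\pt {\it The choice of the sets.} Let $n':=\delta(p,q)$ be the announced level. We check that $\sigma(n')=\varepsilon(p,q)$. Let $n$ satisfy $m(n-1)<n'\leq m(n)$. A coordinate $i\leq k$ of weight at least $n'$ satisfies $\lambda(i)\geq n$, and conversely a coordinate $i<k$ with $\lambda(i)\geq n$ has weight at least $n'$. So the least coordinate of weight $n'$ at which $p$ and $q$ differ is $i_n$. Thus $\varepsilon(p,q)=\pi(n')\eta_n=\sigma(n')$.

This shows that the set chosen by Player II is in $\U_{\delta(p,q),\varepsilon(p,q)}$. Moreover, the run up to this move depends only on $l\leq k$, $p$, $q$ and $\eta_1,\ldots,\eta_{k+2}$. So only finitely many sets occur in a given step, when $\alpha$, $\beta$ and $l$ vary. These are the sets to which we apply $(\dagger)$, and this makes all the answers of Player I legal.

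\pt For each $(\alpha,\beta)\notin\E$ and each $l$, we get a run won by Player II, with infinitely many rises and a flip between any two of them. Its outcome $\big(\varphi(\alpha),\varphi(\beta)\big)$ is therefore not in $R_l$.\eop

\noindent{\bf Proof of Theorem \ref{myc}.} If Player I has a winning strategy in $\game(R_l,P)$ for some $l$ and $P$, then (a) holds, by Proposition \ref{one}. Otherwise, Player II has a winning strategy in all these games, by Borel determinacy, and (b) holds, by Proposition \ref{two}.\eop

\section{Forests and treeable equivalence relations}

\head{The main result}

\noindent{\bf Proof of Theorem \ref{forest}.} Assume first that (a) and (b) both hold. The Lusin--Novikov theorem (18.10 in [K]) gives a Borel map $\theta\!:\!W\to B$ with $\big(x,\theta(x)\big)\in E_{G'}$. There is $k$ such that
$$M:=\big\{x\in\X\mid d_{G'}\big(f(x),\theta(f(x))\big)\leq k\big\}$$
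is not meager. Choose $n$ with $h(n+1)>k$. By the Kuratowski--Ulam theorem, $M$ contains uncountably many points which differ only in the coordinate $n$. Their images by $f$ are in one component of $G'$, so two of them have the same image by $\theta\circ f$. Thus $2h(n+1)\leq2k$, which is absurd.

\pt Let us prove that (a) or (b) holds. Refining the topology, we may assume that $X$ is a closed subset of $\omega^\omega$ and that $W$ is closed. Relativizing, we may assume that $X$ and $W$ are ${\it\Pi}^0_1$, that $G$ is $\Ana$, and that $G$ is $\Bor$ if it is Borel.\medskip

\noindent{\bf Case 1.} No steep ray of $G$ starts in $W$.\medskip

The property ``$A\subseteq X^2$, $s(A)$ is a forest, and no steep ray of $s(A)$ starts in $W$'' is $\Ca$ on $\Ana$. By (E4), there is a $\Bor$ forest $G'\supseteq G$ on $X$ with no steep ray starting in $W$. If $G$ is $\Bor$, then we take $G':=G$. Lemma \ref{noray} applied to $G'$ gives a Borel set, whose intersection with $X$ is as in (a).\medskip

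\noindent{\bf Case 2.} Some steep ray of $G$ starts in $W$.\medskip

Proposition \ref{ray} gives $g\!:\!\X\to W$ and a scale $h$. By (E4), there is a Borel forest $G'\supseteq G$. We set
$$R_l:=\big\{(x,y)\in\X^2\mid d_{G'}\big(g(x),g(y)\big)\leq l\big\}.$$
These relations are Borel and symmetric. Assume that $(z_e,z_{e+1})\in R_l$ for each $e<6$, and that $\ell(z_0,z_6)=N<\infty$. Then
$$2h(N)=d_G\big(g(z_0),g(z_6)\big)=d_{G'}\big(g(z_0),g(z_6)\big)\leq6l.$$
This fails for large $N$, so that condition (a) in Theorem \ref{myc} does not hold. This theorem therefore provides $\varphi$ and $m$. We set $f:=g\circ\varphi$. If $(x,y)\in\E$, then $d_G\big(f(x),f(y)\big)=2h\big(m(\ell(x,y))\big)$. If $(x,y)\notin\E$, then $f(x)$ and $f(y)$ are in different components of $G'$, and thus of $G$. So (b) holds, with the scale $h\circ m$.\eop

\head{Consequences}

\begin{lem}\label{hull} Let $G$ be a Borel forest, and $B$ be a Borel set having a countable intersection with each component of $G$. Let $K\supseteq B$ be the set of points lying on a reduced walk with both ends in $B$. Then $K$ is Borel, and $E_G\cap K^2$ is a countable Borel equivalence relation, generated by the forest $G\cap K^2$.\end{lem}

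\pf The set of triples $(x,b,b')$ such that $b,b'\in B$ and $x$ lies on the reduced walk from $b$ to $b'$ is Borel. Its projection onto $K$ is countable-to-one, so $K$ is Borel. The trace of $K$ on a component is countable and connected.\eop

\noindent{\bf Proof of Theorem \ref{equiv}.} By Theorem \ref{KL}.(a), the two conditions cannot both hold. Let $Y$ be the space of $E$, $H$ be a Borel forest on a Polish space $Z$, and $\psi\!:\!Y\to Z$ be a Borel reduction of $E$ to $E_H$. We define a Borel forest $G$ on $X:=Y\oplus Z$ by adding to $H$ an edge between $y$ and $\psi(y)$, for each $y\in Y$. Then $E_G\cap Y^2=E$. We apply Theorem \ref{forest} with $W:=Y$.

If its condition (b) holds, then $\E\sqsubseteq_cE$. Otherwise we get $B$, with $G'=G$. The Lusin--Novikov theorem gives a Borel map $\theta\!:\!Y\to B$ with $\big(y,\theta(y)\big)\in E_G$. This map reduces $E$ to the treeable countable Borel equivalence relation given by Lemma \ref{hull}.\eop

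\begin{cor} Let $E$ be as in Theorem \ref{equiv}. The following are equivalent:\smallskip

\noindent(1) $E$ is Borel reducible to a treeable countable Borel equivalence relation,\smallskip

\noindent(2) $E$ is essentially countable,\smallskip

\noindent(3) $\E\not\leq_BE$,\smallskip

\noindent(4) $\E\not\sqsubseteq_cE$.\smallskip

\noindent In particular, $\E\sqsubseteq_cE$ if $E$ is not $\mbox{\rm pot}(\boratwo)$.\end{cor}

\pf (1) $\Rightarrow$ (2) and (3) $\Rightarrow$ (4) are clear, (2) $\Rightarrow$ (3) comes from Theorem \ref{KL}.(a), and (4) $\Rightarrow$ (1) comes from the previous proof. A countable Borel equivalence relation is a countable union of graphs of Borel partial maps. Such a graph is potentially closed, so the relation is $\mbox{pot}(\boratwo)$. This property is preserved by Borel reducibility, which gives the last assertion.\eop

We now come back to the setting of [L-Z].

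\begin{cor}\label{pot} Let $X$ be a Polish space, and $A_0,A_1$ be disjoint analytic relations on $X$ such that $G:=\{(x,y)\in s(A_0\cup A_1)\mid x\neq y\}$ is a forest. If $A_0$ is not separable from $A_1$ by a $\mbox{\rm pot}(\boratwo)$ set, then $\E\sqsubseteq_cE_G$.\end{cor}

\pf Otherwise, Theorem \ref{forest} applied with $W:=X$ gives $G'$ and $B$. Let $K$ be given by Lemma \ref{hull} applied to $G'$. For $x\notin K$, let $\nu(x)$ be the neighbor of $x$ in the direction of $K$. The map $\nu$ is Borel, since its graph is analytic. Each edge of $G'$ is in the relation $G'\cap K^2$, which has countable sections, or is of the form $\big(x,\nu(x)\big)$ or $\big(\nu(x),x\big)$. So the union $D$ of $G'$ and the diagonal is a countable union of graphs of Borel partial maps and of inverses of such graphs. Therefore every Borel subset of $D$ is $\mbox{pot}(\boratwo)$. As $A_0\subseteq D$, the separation theorem gives a Borel subset of $D$ separating $A_0$ from $A_1$, which is absurd.\eop

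\noindent{\bf Questions.} (1) Does Theorem \ref{myc} hold with walks of length four instead of six?\smallskip

\noindent(2) Our results concern the equivalence relation generated by a forest. Can the topological assumption also be removed from the results of [L2], which concern the potential complexity of the forest itself?

\section{References}

\noindent[C-L-M]\ \ J. D. Clemens, D. Lecomte and B. D. Miller, Essential countability of treeable equivalence relations, {\it Adv. Math.} 265 (2014), 1-31

\noindent[F-Ka]\ \ H. Furstenberg and Y. Katznelson, Idempotents in compact semigroups and Ramsey theory, {\it Israel J. Math.} 68 (1989), 257-270

\noindent[Ha-Ma-S]\ \ L. Harrington, D. Marker and S. Shelah, Borel orderings, {\it Trans. Amer. Math. Soc.} 310 (1988), 293-302

\noindent[Hi-St]\ \ N. Hindman and D. Strauss, {\it Algebra in the Stone-\v Cech compactification,} de Gruyter, 1998

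\noindent[H]\ \ G. Hjorth, Selection theorems and treeability, {\it Proc. Amer. Math. Soc.} 136 (2008), 3647-3653

\noindent[Kas]\ \ I. G. Kastanas, On the Ramsey property for sets of reals, {\it J. Symbolic Logic} 48 (1983), 1035-1045

\noindent[K]\ \ A. S. Kechris, {\it Classical descriptive set theory,} Springer-Verlag, 1995

\noindent[K-Lo]\ \ A. S. Kechris and A. Louveau, The classification of hypersmooth Borel equivalence relations, {\it J. Amer. Math. Soc.} 10 (1997), 215-242

\noindent[L1]\ \ D. Lecomte, Potential Wadge classes, {\it Mem. Amer. Math. Soc.} 221, 1038 (2013)

\noindent[L2]\ \ D. Lecomte, Acyclicity and reduction, arXiv:1607.04010

\noindent[L-Z]\ \ D. Lecomte and R. Zamora, Injective tests of low complexity in the plane, arXiv:1507.05015

\noindent[M]\ \ Y. N. Moschovakis, {\it Descriptive set theory,} North-Holland, 1980

\noindent[N]\ \ L. Nguyen Van Th\'e, Ramsey degrees of finite ultrametric spaces, ultrametric Urysohn spaces and dynamics of their isometry groups, {\it European J. Combin.} 30 (2009), 934-945

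\end{document}
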